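\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\pr}{pr}
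\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Chern Slopes Below One and Ramified Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\varepsilon>0$ we find an integer $N$ such that a minimal complex surface of general
type with $c_1^2/c_2\le1-\varepsilon$ either contains a curve of canonical degree at most $N$, or is
a ramified cover of degree at most $N$ of another surface. In particular, every surface of general
type with large algebraic fundamental group and $c_1^2<c_2$ is a ramified cover. So is every such
surface with Picard number one, slope at most $1-\varepsilon$ and large volume, whatever its
fundamental group. The threshold $1$ is optimal. The main tool is a finiteness theorem: in the absence
of curves of small degree, the self-correspondences that meet the diagonal in a large divisor
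generate a finite equivalence relation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{The geography problem below slope \texorpdfstring{$1$}{1}}
All varieties are complex. Let $S$ be a minimal nonsingular projective surface of general type. By
Noether's formula, its Chern slope $c_1^2/c_2$ equals $1/3$, $1/2$ or $1$ exactly when $K_S^2$
equals $3\chi$, $4\chi$ or $6\chi$, where $\chi=\chi(\OO_S)$.

Troncoso and Urz\'ua \cite{TU} showed that, with any projective fundamental group prescribed, the
slopes are dense in $[1,3]$. Falla Luza \cite{FL} enlarged the interval to $[1/2,3]$. The new surfaces
have a visible common feature. They are cut out of a product $X\times Y$, with $X$ a double cover of
$\PP^1\times\PP^1$, by equations invariant under the covering involution, so they are all double
covers. We show that, for surfaces without curves of small degree, covers are the only way to get a
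definite distance below slope $1$.

The classical results of this kind concern the line of slope $1/3$: by Castelnuovo's inequality, a
surface with $K_S^2<3p_g-7$ has a non-birational canonical map \cite{Bea}. Reid \cite{Re} proposed
structural statements for the slopes $1/2$ and $1$, and these have been pursued with most success for
surfaces of maximal Albanese dimension. Such a surface has slope at least $1/2$ \cite{Ma,Pa}, with
equality only for double covers of abelian surfaces \cite{BPS,LZ}. At slope $1$, the following
conjecture of Reid was proved very recently by Du and Ling.

\begin{theorem}[{\cite[Thm.~1.1]{DL}}]\label{thm:DL}
If $c_1^2(S)<c_2(S)$, then the Albanese map of $S$ is not birational onto its image.
\end{theorem}

In these results the covering map is supplied in advance by holomorphic $1$-forms. We know of no
comparable statement for regular surfaces with slope between $1/2$ and $1$, where there is no
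candidate for the map.

\subsection{Results}
We say that $S$ is a \emph{ramified cover of degree $n$} if there is a dominant rational map
$S\dashrightarrow S_0$ of degree $n$ onto a surface, such that the sum of the curves of $S$ along
which it is ramified is a big divisor. Ramification along a curve $C$ means that the valuation
$\ord_C$ is ramified over $\CC(S_0)$. Necessarily $n\ge2$.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is an integer $N=N(\varepsilon)$ with the following property. If $S$
is a minimal surface of general type with
\[
c_1^2(S)\le(1-\varepsilon)\,c_2(S),
\]
then $S$ contains a curve $C$ with $K_S\cdot C\le N$, or $S$ is a ramified cover of degree at most $N$.
\end{theorem}

There is no assumption on the irregularity or on $\pi_1(S)$. The statement is false for
$\varepsilon=0$; see \S\ref{sec:limits}.

In two standard situations the first alternative can be discarded. Recall that $S$ has \emph{large
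algebraic fundamental group} if, for every irreducible curve in $S$, the fundamental group of its
normalisation has infinite image in $\pi_1^{\mathrm{alg}}(S)$. This holds, for instance, when $S$ has a
finite morphism to an abelian variety, to a product of curves of positive genus, or to a compact
manifold covered by a bounded symmetric domain.

\begin{corollary}\label{cor:large}
A surface of general type with large algebraic fundamental group and $c_1^2<c_2$ is a ramified cover.
If its slope is at most $1-\varepsilon$, the degree can be taken at most $N(\varepsilon)$.
\end{corollary}

\begin{corollary}\label{cor:picard}
A surface of general type with Picard number one, slope at most $1-\varepsilon$ and
$K_S^2>N(\varepsilon)^2$ is a ramified cover of degree at most $N(\varepsilon)$.
\end{corollary}

Thus, among surfaces with large algebraic fundamental group, those which are not ramified covers have
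their slopes in the original interval $[1,3]$ of \cite{TU}.

The covering map is canonical, and is found inside $S\times S$. Let $Y$ be the blow-up of $S\times S$
along the diagonal $\Delta$, let $E$ be the exceptional divisor, and let $A$ be the pullback to $Y$ of
$\pr_1^*K_S+\pr_2^*K_S$.

\begin{definition}\label{def:refl}
Let $k\ge1$ be an integer. An irreducible surface $Z\subset S\times S$ other than $\Delta$ is a
\emph{$k$-reflection} if $kE-A$ is pseudoeffective on the strict transform of $Z$.
\end{definition}

The model is the graph of the involution of a double cover whose ramification curve makes up a fixed
fraction of $K_S$. Write $\delta(S)$ for the minimum of $K_S\cdot C$ over all curves $C\subset S$.

\begin{theorem}\label{thm:finite}
For every $k$ there is an integer $N_k$ such that, if $\delta(S)>N_k$, then every $k$-reflection
dominates both factors, and the field
\[
\CC(S)_k:=\{f\in\CC(S):\ \pr_1^*f=\pr_2^*f\ \text{on every $k$-reflection}\}
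\]
satisfies $[\CC(S):\CC(S)_k]\le N_k$.
\end{theorem}

Most of the paper is devoted to this theorem. A correspondence of bounded degree need not have any
nonconstant invariant function, as Hecke correspondences show. In the language of
\cite{Kr,Bel}, the theorem says that a large fixed divisor forces a correspondence to be finitary.

\subsection{Strategy}
A surface of slope at most $1-\varepsilon$ with $\delta(S)$ large has a $k$-reflection for any fixed
$k>32/\varepsilon$ (\S\ref{sec:forced}). The reason is that $c_1^2-c_2$ governs the Euler
characteristics of the thickenings of $\Delta$, and a negative value can only be caused by a surface in
a base locus on $Y$. The blow-up of the diagonal, and the divisor cut by $\Delta$ on a correspondence,
also play a central part in \cite{DL}, where the correspondence comes from a projection to $\PP^2$.

To prove Theorem \ref{thm:finite} we join two generic points of $S$ when they lie on a $k$-reflection,
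as in the generic graph of \cite{Kr}. Adjacent points collide along a large divisor. Heights are
bounded on this graph, so a determinant argument bounds the average number of collisions per point in a
finite set of vertices (\S\ref{sec:graph}). On the other hand, every step outwards in a ball creates new
collisions, and later steps inherit them. Hence the graph has bounded diameter (\S\ref{sec:proof}).

The difficulty is that collisions in a surface add up only when the colliding points are collinear. In
\S\ref{sec:collisions} we use an averaging argument to find a region of the graph where they almost
always are.

\section{Separation and partial ampleness}\label{sec:prelim}

Throughout, $K=K_S$, $L=\OO_S(2K)$ and $V=H^0(S,L)$, so that $\dim V=\chi+K^2$. If $\delta(S)>0$ then
$K$ is ample. In that case $S$ has a K\"ahler--Einstein metric \cite{Yau}, so the symmetric powers of
$\Omega_S$ are semistable with respect to $K$.

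\begin{lemma}\label{lem:sep}
If $\delta(S)>10\,l$, then $V\to H^0(L|_\zeta)$ is surjective for every subscheme $\zeta$ of length at
most $l$. The same holds after any extension of the ground field.
\end{lemma}

\begin{proof}
By Beltrametti and Sommese \cite{BS}, if $M$ is nef with $M^2\ge4l+1$ and $K+M$ fails to separate a
subscheme of length $l$, then $M\cdot C<2l$ for some nonzero effective divisor $C$. Take $M=K$, and note
that $K^2>5l$ because $|2K|\neq\emptyset$. The conclusion is the surjectivity of a map of vector bundles
on the Hilbert scheme of points, so it survives field extension.
\end{proof}

A line bundle $D$ on a projective scheme is \emph{$1$-ample} if $H^i(\mathcal F\otimes D^m)=0$ for
every coherent sheaf $\mathcal F$, all $i\ge2$ and $m\gg0$.

\begin{theorem}\label{thm:qample}
Let $D$ be a line bundle on a complex projective scheme.
\begin{enumerate}[label=\textup{(\alph*)}]
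\item $D$ is $1$-ample if its restriction to its augmented base locus is $1$-ample
\cite[Thm.~1.1]{Br}.
\item $D$ is $1$-ample if and only if it is so on every reduced irreducible component. It suffices to
test the definition on line bundles $\mathcal F$ \cite[Lem.~2.1, Prop.~2.3]{Ot}.
\item On an integral surface, $D$ is $1$-ample if and only if $-D$ is not pseudoeffective
\cite[Thm.~9.1]{To}.
\end{enumerate}
\end{theorem}

\section{Forced surfaces and a Chern number inequality}\label{sec:forced}

Fix $k\ge1$ and put
\[
d:=\sum_{j<6k}(j+1)(5j+4)^2 .
\]
In this section $\delta(S)$ is assumed large in terms of $k$. Let $I$ be the ideal of $\Delta$, and let
$\mathfrak B\subset S\times S$ be the common zero locus of the space
$U:=H^0\big((L\boxtimes L)\otimes I^{6k}\big)\subset V\otimes V$.

\begin{lemma}\label{lem:base}
The geometric generic fibre of either projection $\mathfrak B\to S$ has at most $d$ points. In
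particular $\dim\mathfrak B\le2$.
\end{lemma}

\begin{proof}
As $L$ is very ample, $T_S(5K)\simeq\Omega_S\otimes L^2$ is globally generated. Hence $\Omega_S$ embeds
in $\OO(5K)^{\oplus2}$, and $\Sym^j\Omega_S\otimes L^2$ embeds in $\OO((5j+4)K)^{\oplus(j+1)}$. For
$t\ge2$ we have $h^0(tK)=\chi+\binom t2K^2\le t^2\dim V$. Therefore
\[
\operatorname{codim}U\le\sum_{j<6k}h^0(\Sym^j\Omega_S\otimes L^2)\le d\dim V .
\]

Suppose the fibre over a geometric generic point $o$ contains distinct points $z_0,\dots,z_d$. By Lemma
\ref{lem:sep} there are $s_0,\dots,s_d\in V$ such that the matrix $(s_j(z_i))$ is invertible. If
$\sum_jf_j\otimes s_j$ lies in $U$, then $\sum_jf_j(o)s_j(z_i)=0$ for all $i$. So $f_j(o)=0$, that is
$f_j=0$, for all $j$. Thus $\operatorname{codim}U\ge(d+1)\dim V$, a contradiction. Finally, a
subvariety of $S\times S$ of dimension at least $3$ dominates one of the factors, with infinite fibres.
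\end{proof}

\begin{proposition}\label{prop:forced}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every $k$-reflection lies in $\mathfrak B$ and dominates both factors.
\item If $S$ has no $k$-reflection, then $k^2(c_2-c_1^2)\le(8k+24)\,c_1^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $D=A-kE$. Since $L$ is very ample, $2A-E$ is globally generated, and so $4A-E$ is ample. The
decomposition
\[
6D=(2A-6kE)+E+(4A-E)
\]
shows that the augmented base locus of $D$ lies in the union of $E$ and the preimage of $\mathfrak B$.
It also shows that $D$ is big on every surface not contained in that union.

(a) By the last remark, a $k$-reflection $Z$ lies in $\mathfrak B$. Suppose it does not dominate the
first factor. Then it is covered by a family of irreducible curves $\{x\}\times C$, on whose strict
transforms $D$ has degree $K\cdot C-k\operatorname{mult}_xC$. This degree is positive: $L$ separates
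$(2k+1)$-jets, so $2K\cdot C\ge(2k+1)\operatorname{mult}_xC$. This contradicts the pseudoeffectivity of
$-D$. The second factor is treated symmetrically.

(b) We have $E=\PP(\Omega_S)$ and $D|_E=2K+k\xi$, where $\xi$ is the tautological class. For a line
bundle $M$ on $S$, an integer $a$ and $m\gg0$,
\[
H^i(E,mD+a\xi+M)=H^i\big(S,\Sym^{km+a}\Omega_S\otimes\OO(2mK)\otimes M\big).
\]
This vanishes for $i=3$, and for $i=2$ by Serre duality and semistability. So $D|_E$ is $1$-ample. By
Lemma \ref{lem:base}, the other components of the union above have dimension at most $2$. By
hypothesis and Theorem \ref{thm:qample}(c), $D$ is $1$-ample on each of them. Hence $D$ is $1$-ample
on $Y$.

Let $P_m$ be the restriction of $\OO(mK)\boxtimes\OO(mK)$ to the scheme defined by $I^{km}$. For
$m\gg0$ and $i\ge1$ we get $H^i(P_m)=H^{i+1}(Y,mD)=0$, so $\chi(P_m)\ge0$. The sheaf $P_m$ is filtered
with quotients $\Sym^j\Omega_S\otimes\OO(2mK)$, $j<km$. Using $\xi^3=c_1^2-c_2$ and
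$\xi^2K=\xi K^2=c_1^2$, Riemann--Roch gives
\[
\chi(P_m)=\sum_{j<km}\frac{(j\xi+2mK)^3}{6}+O(m^3)
=\frac{k^2m^4}{24}\Big[k^2(c_1^2-c_2)+(8k+24)c_1^2\Big]+O(m^3).\qedhere
\]
\end{proof}

\section{The graph of generic points}\label{sec:graph}

Let $F$ be an algebraic closure of $\CC(S)$. A \emph{vertex} is a $\CC$-embedding $y:\CC(S)\to F$, that
is, an $F$-point of $S$ lying over the generic point. We write $F_y$ for its image and $o$ for the
inclusion. Two vertices $y,z$ are \emph{adjacent} if $(y,z)$ lies on a $k$-reflection.

The group $\Aut(F/\CC)$ acts on this graph, transitively on the vertices. By Lemma \ref{lem:base} and
Proposition \ref{prop:forced}(a), each vertex has at most $d$ neighbours. So the ball $B_r(y)$ of
radius $r$ has at most
\[
b_r:=(d+1)^r
\]
vertices. Since $\Gal(F/F_y)$ preserves that ball,
\begin{equation}\label{eq:deg}
[F_yF_z:F_y]\le b_r\qquad\text{for }z\in B_r(y).
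\end{equation}

Let $R$ be an integer, to be fixed in \S\ref{sec:collisions} in terms of $k$ alone. From now on
$\delta(S)$ is large in terms of $k$ and $R$. Choose a nonsingular projective model $W$ of the
compositum of the fields $F_y$, $y\in B_R(o)$, on which each of these vertices is a morphism
$y:W\to S$. The degree $\nu$ of $o:W\to S$ is at most $b_R!$. Put
\[
\beta:=\frac{o^*K}{\nu K^2},\qquad h(y):=\beta\cdot y^*K .
\]
Thus $\beta$ is nef, $h(o)=1$, and the \emph{height} $h$ is constant on orbits of $\Gal(F/F_o)$.

For each prime divisor $\Gamma\subset W$ with $\beta\cdot\Gamma>0$, choose an extension $v$ of
$\ord_\Gamma$ to $F$, and give it the weight $w_v:=\beta\cdot\Gamma$. Sums over $v$ always run over these
valuations. For distinct $y,z\in B_R(o)$ define
\[
a_y(v):=1+\ord_\Gamma(\text{ramification divisor of }y),\qquad
c_v(y,z):=\ord_\Gamma\big((y,z)^{-1}I\big).
\]
The \emph{contact} $c_v(y,z)$ is positive exactly when $y$ and $z$ specialise to the same point of $S$
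over the residue field of $v$. A \emph{cluster} is a set of vertices with pairwise positive contact.
The Hurwitz formula and Definition \ref{def:refl} give
\begin{align}
\sum_vw_v\big(a_y(v)-a_z(v)\big)&=h(z)-h(y),\label{eq:hurwitz}\\
\sum_vw_v\,c_v(y,z)&\ge\frac{h(y)+h(z)}{k}\qquad\text{if $y,z$ are adjacent.}\label{eq:edge}
\end{align}
For \eqref{eq:edge}, pull $kE-A$ back to a blow-up of $W$ and intersect with $\beta$, which has degree
zero on the new curves.

The point of the next statement is that its constant does not depend on $R$.

\begin{proposition}[Bounded heights]\label{prop:height}
Put $H:=2d(k+1)^3$. Then $1/H\le h(y)\le H$ for every $y\in B_R(o)$.
\end{proposition}

\begin{proof}
For a vector bundle $\cE$ on $S$, let $J^m\cE$ be its bundle of jets of order less than $m$. It has
graded pieces $\Sym^j\Omega_S\otimes\cE$, $j<m$, so
\[
c_1(J^m\cE)=\frac{m^3-m}{6}\,(\operatorname{rk}\cE)\,K+\frac{m(m+1)}2\,c_1(\cE).
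\]

Let $y\ne o$, and let $y_0$ be a neighbour of $y$ closer to $o$. Let $X$ and $X_0$ be the orbits of $y$
and $y_0$ under $\Gal(F/F_o)$. They are disjoint, and every vertex of either has a neighbour in the
other. In particular $|X_0|\le d|X|$.

Let $p,q:W_0\to S$ be the morphisms given by $o,y_0$ on a nonsingular projective model of $F_oF_{y_0}$.
The bundle $\cE=(p_*q^*L)^{\vee\vee}$ has rank $|X_0|$ and first Chern class
$p_*q^*L-\frac12p_*K_{W_0/S}$. Hence $\beta\cdot o^*c_1(\cE)\le2|X_0|h(y_0)$. Elements of $V$ give
sections of $\cE$.

Take $n=16d(k+1)^2$ and $m=(k+1)n$, and consider the evaluation map
\[
V\otimes\OO_W\longrightarrow o^*J^m\cE\ \oplus\ \bigoplus_{z\in X}z^*J^nL .
\]
Since $p$ and $q$ are generically \'etale, over $F$ this is the restriction to the points of $X_0$ with
multiplicity $m$ and to those of $X$ with multiplicity $n$. It is generically surjective by Lemma
\ref{lem:sep}. Its image $\cG$ is globally generated, so $\beta\cdot c_1(\cG)\ge0$.

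Let $\cG'$ be the kernel of the projection of $\cG$ to the first summand. Fix $v$, with divisor
$\Gamma$ and uniformiser $t$. Fix $z\in X$ and a neighbour $z_0\in X_0$ of $z$, and put
$c=c_v(z,z_0)$. On $S\times\operatorname{Spec}\OO_{W,\Gamma}$, the ideals of the sections $z_0$ and $z$
satisfy $I_{z_0}\subset I_z+(t^c)$, whence $I_{z_0}^m\subset I_z^n+(t^{(m-n)c})$. An element of
$V\otimes\OO_{W,\Gamma}$ mapping into $\cG'$ lies in $I_{z_0}^m$, because it does so over $F$ and
$\OO/I_{z_0}^m$ has no $t$-torsion. So the $z$-component of $\cG'$ is divisible by $t^{(m-n)c}$.

Summing over $v$ and using \eqref{eq:edge}, we obtain
\[
0\le|X_0|\Big(\frac{m^3-m}6+m(m+1)h(y_0)\Big)
+|X|\,n(n+1)\,h(y)\Big(\frac{n-1}6+1-\frac{m-n}{2k}\Big).
\]
The last bracket equals $\frac56-\frac n3\le-\frac n4$. Hence
$\frac14n^3h(y)\le d\big(\frac16m^3+2m^2h(y_0)\big)$, and so $h(y)\le\frac12H+\frac12h(y_0)$. The upper
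bound follows by induction on the distance from $o$.

By transitivity we may exchange $o$ and $y$ in the upper bound, which gives
$o^*K\cdot y^*K\le H(y^*K)^2$. The Hodge index inequality
$(o^*K\cdot y^*K)^2\ge(o^*K)^2(y^*K)^2$ then gives $h(y)\ge1/H$.
\end{proof}

Call $v$ \emph{exceptional} if its divisor is mapped to a point by some $y\in B_R(o)$. For every other
$v$ and every $y\in B_R(o)$, the value group of $v$ on $F_y$ is $a_y(v)\mathbb Z$.

\begin{lemma}\label{lem:exc}
There is a constant $C_0=C_0(k,R)$ such that $\sum_{v\ \mathrm{exceptional}}w_va_z(v)\le C_0/\delta(S)$
for every $z\in B_R(o)$.
\end{lemma}

\begin{proof}
Fix $y\in B_R(o)$. Choose a sequence of point blow-ups $\pi:S'\to S$ such that each divisor of $W$
contracted by $y$ dominates a curve of $S'$. After blowing up $W$, which changes no weight, $y$ lifts to
$y':W\to S'$. Write the nef class $y'_*o^*K$ as $\pi^*M-\sum m_jE_j$, where the $E_j$ are the total
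transforms of the exceptional curves.

The integer $m_j=K\cdot o_*y'^*E_j$ is the canonical degree of an effective divisor, so it is $0$ or at
least $\delta(S)$. By nefness and the Hodge index theorem,
$\sum m_j^2\le M^2\le(M\cdot K)^2/K^2\le\nu^2H^2K^2$. Therefore
\[
\beta\cdot y'^*K_{S'/S}=\frac{\sum m_j}{\nu K^2}\le\frac{\nu H^2}{\delta(S)} .
\]
A divisor $\Gamma$ contracted by $y$ maps, with some ramification index $e$, onto a curve of
coefficient $l\ge1$ in $K_{S'/S}$. Then $a_y(v)=e(1+l)\le2el$. So the sum of $w_va_y(v)$ over the
divisors contracted by $y$ is at most $2\nu H^2/\delta(S)$.

If $\Gamma$ is contracted by $y$ but not by $z$, then $a_z(v)\le\deg z\le\nu H^2\le\nu H^2a_y(v)$,
again by the Hodge index theorem. Summing over $y\in B_R(o)$ finishes the proof.
\end{proof}

For $X\subset B_R(o)$, let $\iota_v(X)$ be the length of the cokernel of
$V\otimes\OO_{W,\Gamma}\to\bigoplus_{z\in X}z^*L$, which is the least valuation of a maximal minor. Let
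$\psi(r)$ be the sum of the first $r$ terms of the sequence $0,1,1,2,2,2,3,\dots$ of degrees of
monomials in two variables. The function $\psi$ is superadditive, and $\psi(r)/r\to\infty$.

\begin{lemma}\label{lem:index}
Let $X\subset B_R(o)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sum_vw_v\,\iota_v(X)\le2H|X|$.
\item $\iota_v(X)\ge\sum_i\iota_v(X_i)$ for every partition $X=\bigsqcup X_i$.
\item If $X$ is a cluster, choose \'etale coordinates at its point of specialisation. Then $\iota_v(X)$
is at least the least valuation of a determinant obtained by evaluating $|X|$ monomials at the points
of $X$.
\item $\iota_v(X)\ge\int_0^\infty\sum_{X'}\psi(|X'|)\,ds$, where $X'$ runs over the classes in $X$ of the
equivalence relation $c_v\ge s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $V\otimes\OO_W$ in $\bigoplus z^*L$ has full rank and is globally generated. So its
$\beta$-degree $2\sum h(z)-\sum w_v\iota_v(X)$ is nonnegative, which gives (a). Part (b) is Laplace
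expansion. Part (c) holds because local functions are power series in the coordinates, with integral
coefficients.

For (d), it suffices to prove the inequality for the invariant $\iota'(X)$ defined by monomial
determinants, where $X$ is any finite set of integral points of the affine plane. This invariant is
unchanged by translations and satisfies (b). Let $s_0$ be the least contact between two points of $X$.
Move one point to the origin and divide the coordinates by $t^{s_0}$, obtaining a set $X_1$. Then
$\iota'(X)\ge s_0\psi(|X|)+\iota'(X_1)$. All contacts have dropped by $s_0$, so $X_1$ splits into at
least two clusters, and we conclude by induction on $|X|$.
\end{proof}

\section{Collisions}\label{sec:collisions}

\subsection{Logarithmic contact}
Contact is distorted by ramified maps, so we introduce a variant that is not. For distinct vertices
$y,z$ put
\[
\ell_v(y,z):=\max\Big\{0,\ \inf_{f\in\CC(S)^*}v\Big(\frac{z(f)}{y(f)}-1\Big)\Big\}.
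\]
A positive value of $\ell_v(y,z)$ lies in the value group of $F_yF_z$, which is discrete. For $s>0$, let
$\cU_s$ be the group of those $g\in\Aut(F/\CC)$ with $v(gf/f-1)\ge s$ for all $f\in F^*$.

\begin{lemma}\label{lem:log}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item The group $\cU_s$ is torsion-free and acts freely on the vertices. Distinct vertices $y,z$ lie in
the same orbit if and only if $\ell_v(y,z)\ge s$.
\item For distinct $y,z\in B_R(o)$ we have $\ell_v(y,z)\le c_v(y,z)\le a_y(v)+\ell_v(y,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $t_1,t_2\in F_y$ such that $t_1$ is a unit with nonconstant residue and $v(t_2)>0$.

We first prove a rigidity statement. Let $F_1\subset F$ be finite over $\CC(t_1,t_2)$. Let
$\gamma:F_1\to F$ be an embedding over $\CC(t_1,t_2)$ with $v(\gamma f/f-1)>0$ for all $f\neq0$. We
claim that $\gamma$ is the inclusion. If not, let $\pi\in F$ have valuation $\min_fv(\gamma f/f-1)$, and
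put $\partial=(\gamma-1)/\pi$. Modulo the maximal ideal, $\partial$ induces a derivation on the residue
field of $F_1$. It kills the residue of $t_1$, so it is zero. The homomorphism sending $f\in F_1^*$ to
the residue of $\partial f/f$ therefore kills the units and $t_2$, and so it vanishes. This contradicts
the choice of $\pi$.

Rigidity shows that the action is free. The group is torsion-free because $g^nf-f$ equals $n(gf-f)$ plus
terms of higher valuation.

It remains to find $g\in\cU_s$ with $gy=z$ when $\ell_v(y,z)\ge s$. On any finite extension of $F_y$,
the forms $dt_i/t_i$ are a basis of the module of $1$-forms with a logarithmic pole at $v$, and this
module contains every $df/f$. Hence the commuting derivations $\partial_i=t_i\,\partial/\partial t_i$ of
$F$ satisfy $v(\partial_if)\ge v(f)$. Put $\varphi=zy^{-1}$ and $e_i=\log(\varphi(t_i)/t_i)$, so that
$v(e_i)\ge s$. The series
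\[
g(f)=\sum_{i,j\ge0}\frac{e_1^ie_2^j}{i!\,j!}\,\partial_1^i\partial_2^jf
\]
defines an embedding of $F$ in its completion, with $v(gf/f-1)\ge s$ and $g(t_i)=\varphi(t_i)$. Its
image is the algebraic closure of $\CC(\varphi(t_1),\varphi(t_2))$, namely $F$. So $g\in\cU_s$, and
rigidity applied to $g^{-1}\varphi$ gives $gy=z$.

(b) The first inequality follows by applying the definition to local functions. For the second we may
assume that $c:=c_v(y,z)>a_y(v)$. Let $f_1,f_2$ be \'etale coordinates on $S$ at the point of
specialisation. Their differentials, pulled back by $y$, span a submodule of colength $a_y(v)$ in the
module of logarithmic forms. So each partial derivative lowers the valuation $v\circ y$ by at most
$a_y(v)$. For a local function $f$, Taylor's formula in the increments $z(f_i)-y(f_i)$ now gives
$v(z(f)/y(f)-1)\ge c-a_y(v)$. The same bound follows for quotients of local functions.
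\end{proof}

\subsection{A vertex with little logarithmic contact}
For $\rho\ge1$ and a vertex $y$ put
\[
\ell_v^\rho(y):=\max_{z\in B_\rho(y)\smallsetminus\{y\}}\ell_v(y,z),
\]
an empty maximum being $0$.

\begin{proposition}\label{prop:good}
Given $\rho\ge1$ and $\eta>0$, there is $R_0=R_0(k,\rho,\eta)$ such that, if $R\ge R_0$, some vertex $x$
satisfies $B_\rho(x)\subset B_R(o)$ and $\sum_vw_v\,\ell_v^\rho(x)\le\eta$.
\end{proposition}

\begin{proof}
For a finitely supported function $u\ge0$ on the vertices, put
\[
\hat\psi(u)=\int_0^\infty\psi\big(|\{u>t\}|\big)\,dt ;
\]
this is the Lov\'asz extension \cite{Lo} of $\psi$. It is the minimum, over all orderings
$y_1,y_2,\dots$ of the support, of $\sum_iu(y_i)(\psi(i)-\psi(i-1))$. So $\hat\psi$ is homogeneous and
superadditive. The same is then true of $\Psi_{v,s}(u):=\sum_\cD\hat\psi(u|_\cD)$, where $\cD$ runs over
the orbits of the group $\cU_s$ attached to $v$. Put
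\[
\Psi(u):=\sum_vw_v\int_0^\infty\Psi_{v,s}(u)\,ds .
\]
Apply Lemma \ref{lem:index}(a),(d) to the level sets of $u$, and use $\ell_v\le c_v$. We find that
\begin{equation}\label{eq:Psibound}
0\le\Psi(u)\le2H\qquad\text{if $u$ has total mass $1$ and is supported in $B_R(o)$.}
\end{equation}

Choose $r$ with $\eta\psi(r)\ge2Hr+1$. Let $n\le b_{\rho r}$ be the number of vertices in a ball of
radius $\rho r$. Let $Q$ be the operator that spreads the mass at each vertex $y$ uniformly over
$B_{\rho r}(y)$.

Fix $v$, $s$ and an orbit $\cD=\cU_s\,y$. Since $\cU_s$ preserves the graph,
\[
Q(u|_\cD)=\sum_{z\in B_{\rho r}(y)}u_z,\qquad u_z:=\frac1n\sum_{g\in\cU_s}u(gy)\,\one_{gz}.
\]
Each $u_z$ is supported on one orbit, and $\hat\psi(u_z)=\hat\psi(u|_\cD)/n$ because the action is free.
Hence $\Psi_{v,s}(Q(u|_\cD))\ge\hat\psi(u|_\cD)$.

Suppose moreover that $y\in\cD$ can be chosen with $\ell_v^\rho(y)\ge s$. Then $\gamma y\in B_\rho(y)$ for
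some $\gamma\ne1$ in $\cU_s$. The vertices $z=\gamma^iy$, $0\le i<r$, are distinct and lie in
$B_{\rho r}(y)\cap\cD$. The sum of the corresponding $u_z$ is a combination of indicator functions of
$r$-element subsets of $\cD$, with nonnegative coefficients adding up to $u(\cD)/n$. So in this case
\[
\Psi_{v,s}\big(Q(u|_\cD)\big)\ge\Big(1-\frac rn\Big)\hat\psi(u|_\cD)+\frac{\psi(r)}n\,u(\cD).
\]
Summing over $\cD$, integrating in $s$ and summing over $v$, we get
\[
\Psi(Qu)\ge\Psi(u)+\frac{\psi(r)\,G(u)-r\,\Psi(u)}{n},\qquad
G(u):=\sum_yu(y)\sum_vw_v\,\ell_v^\rho(y).
\]

Take $R_0=(2Hb_{\rho r}+2)\rho r$ and consider the functions $Q^j\one_o$ for $0\le j\le2Hn$. If $G$
exceeded $\eta$ on all of them, then $\Psi$ would increase by at least $1/n$ at each of $2Hn+1$ steps,
contradicting \eqref{eq:Psibound}. So $G(Q^j\one_o)\le\eta$ for some such $j$, and a vertex in the
support of $Q^j\one_o$ has the required properties.
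\end{proof}

We can now fix the constants, all depending on $k$ alone:
\[
r_0=7kH^2,\qquad r_1=3r_0,\qquad b=b_{2r_1},\qquad\rho=18r_1b^6,\qquad
\eta=\frac1{4kHb_\rho^2},\qquad R=R_0(k,\rho,\eta).
\]
We assume $\delta(S)\ge2kHC_0$. Let $x$ be given by Proposition \ref{prop:good}, and write
$B_j=B_j(x)$. Call $v$ \emph{clean} if it is not exceptional and $\ell^\rho_v(x)=0$.

\begin{lemma}\label{lem:clean}
Let $y,z\in B_{\rho/2}$ be distinct. Then $\ell_v(y,z)=0$ for every clean $v$, and
\[
\sum_{v\ \mathrm{not\ clean}}w_v\big(a_y(v)+\ell_v(y,z)\big)\le\frac1{kH}.
\]
\end{lemma}

\begin{proof}
If $z=gy$ with $g\in\cU_s$, then $gx\ne x$ and $gx\in B_\rho$. So $\ell_v(y,z)\le\ell_v^\rho(x)$. This
proves the first assertion, and bounds the contribution of the terms $\ell_v$ by $\eta$.

If $v$ is neither clean nor exceptional, \eqref{eq:deg} gives
$\ell_v^\rho(x)\ge a_x(v)/b_\rho\ge a_y(v)/b_\rho^2$. Together with Lemma \ref{lem:exc}, this bounds the
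whole sum by $\eta+b_\rho^2\eta+C_0/\delta(S)\le1/(kH)$.
\end{proof}

\subsection{Clusters at a clean valuation}
In this subsection $v$ is a fixed clean valuation, with residue field $\kappa$, and $a_z=a_z(v)$. For
$f,f'\in F^*$ write $f\approx f'$ if $v(f/f'-1)>0$. Let $\cI\subset\Aut(F/\CC)$ be the group of
automorphisms that preserve the valuation ring of $v$ and act trivially on $\kappa$. Then
$v\circ g=\lambda(g)v$ for a homomorphism $\lambda:\cI\to\mathbb Q_{>0}$.

For $z\in B_{\rho/2}$, the valuation ring of $F_z$ is $z(\OO_{S,C})$ for some curve $C\subset S$. Let
$\alpha_z$ be a uniformiser, so that $v(\alpha_z)=a_z$. We use three facts.
\begin{enumerate}[label=\textup{(I\arabic*)}]
\item The stabiliser $\Theta_z$ of $z$ in $\cI$ is the inertia group of $F/F_z$. The valuation ring
$\cA_z$ of its fixed field is a strict henselisation of $\OO_{S,C}$, with uniformiser $\alpha_z$ and
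residue field $\kappa$. If $v(t)/a_z$ has denominator $q$, then the residues of $\theta t/t$, for
$\theta\in\Theta_z$, are exactly the $q$-th roots of unity.
\item For distinct $z,z'\in B_{\rho/2}$, we have $c_v(z,z')>0$ if and only if $z'=gz$ for some
$g\in\cI$. In that case $a_{z'}=\lambda(g)a_z$.
\item If $g,g'\in\cI$ and $z,gz,g'z\in B_{\rho/2}$, then $gz=g'z$ if and only if
$g\alpha_z\approx g'\alpha_z$.
\end{enumerate}

Fact (I1) is ramification theory in residue characteristic zero \cite[Ch.~VI, \S12]{ZS}. For (I2),
positive contact means that $z'z^{-1}$ identifies the two valuation rings and is the identity on their
residue fields. It extends to an automorphism of $F$ preserving the valuation ring, since the extensions
of a valuation are conjugate. Its action on $\kappa$ can then be cancelled by an element of the
decomposition group of $F/F_{z'}$. The converse is clear. For (I3), every element of $F_z^*$ is a unit
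times a power of $\alpha_z$. So if $g\alpha_z\approx g'\alpha_z$ and $gz\ne g'z$, then
$\ell_v(gz,g'z)>0$, contrary to Lemma \ref{lem:clean}.

\begin{proposition}[Collinearity]\label{prop:collinear}
For every cluster $X\subset B_{r_1}$,
\[
\iota_v(X)\ge\sum_{\{y,y'\}\subset X}\min(a_y,a_{y'}),
\]
the sum being over unordered pairs of distinct vertices.
\end{proposition}

\begin{proof}
Fix $z\in X$, and put $\alpha=\alpha_z$ and $\Sigma=\{g\in\cI:gz\in X\}$. Each $g\in\Sigma$ moves $z$ a
distance at most $2r_1$. By \eqref{eq:deg}, $\lambda(g)$ is a quotient of two positive integers not
exceeding $b$. All vertices met below lie within distance $9r_1b^6=\rho/2$ of $x$, so (I1)--(I3) apply
to them. Choose $\tau\in\OO_{S,C}$ nonconstant on $C$. We claim that there is $T\in\cA_z$, with the same
residue as $z(\tau)$, such that
\begin{equation}\label{eq:T}
v(gT-T)\ge b^3a_z\qquad\text{for all }g\in\Sigma .
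\end{equation}

Grant this. Then $T$ and $\alpha$ are \'etale coordinates at the point of specialisation of $X$, and
their values at $gz$ are $gT$ and $g\alpha$. Translate the first coordinate so that it vanishes at $z$,
and apply Lemma \ref{lem:index}(c). A determinant involving the first coordinate has valuation at least
$b^3a_z$. This is at least the required sum, since $|X|\le b$ and $a_y\le ba_z$ for $y\in X$. Any other
determinant is divisible by the Vandermonde determinant of the values of $\alpha$, whose valuation is
also at least that sum. It remains to prove the claim.

\smallskip
\emph{Case 1: $\lambda(g)=1$ for all $g\in\Sigma$.} Let $\zeta(g)\in\kappa^*$ be the residue of
$g\alpha/\alpha$; it is multiplicative in $g$. For $g\in\Sigma$ and $\theta\in\Theta_z$ we have
$\theta g\alpha\approx g\alpha$, so $g^{-1}\theta g\in\Theta_z$ by (I3). Hence $g\cA_z\subset\cA_z$. In
the same way $gg'z=g'gz$ for $g,g'\in\Sigma$, so these elements commute on $\cA_z$.

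Start with $T=z(\tau)$, and suppose that the positive integer $\mu=\min_{g\in\Sigma}v(gT-T)/a_z$ is less
than $b^3$. Let $\omega(g)$ be the residue of $(gT-T)/\alpha^\mu$. Then
\[
\omega(gg')=\omega(g)+\zeta(g)^\mu\omega(g').
\]
If $\zeta(g)^\mu=1$, then $g^\mu z=z$ by (I3), so $\mu\,\omega(g)=\omega(g^\mu)=0$. Since $\omega$ does
not vanish on $\Sigma$, some $g_0\in\Sigma$ has $\zeta(g_0)^\mu\ne1$. The relation
$\omega(gg_0)=\omega(g_0g)$ then gives $\omega(g)=\omega_0\,(\zeta(g)^\mu-1)$ on $\Sigma$, for a constant
$\omega_0\in\kappa$. Subtracting from $T$ a lift of $\omega_0$ times $\alpha^\mu$ increases $\mu$.
Repeating this step, we reach \eqref{eq:T}.

\smallskip
\emph{Case 2: $\lambda$ is not identically $1$ on $\Sigma$.} Choose $g_0\in\Sigma\cup\Sigma^{-1}$ with
$\lambda(g_0)\ge1+1/b$, and put $y=g_0^{\,b^6}z$. By Bernoulli's inequality, $a_y\ge b^5a_z$. Put
$T_0=y(\tau)$.

Let $g\in\Sigma$. By (I1), the elements $\theta\in\Theta_y$ with $\theta g\alpha_y\approx g\alpha_y$ form
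a subgroup of index at most $b$. By (I3), this subgroup fixes $gy$. So it fixes $gT_0-T_0$, an element of
positive valuation. Therefore
\[
v(gT_0-T_0)\ge a_y/b\ge b^4a_z .
\]
This applies in particular to $g\in\Theta_z\subset\Sigma$. Let $T\in\cA_z$ be the average of the finitely
many conjugates of $T_0$ under $\Theta_z$. Then $v(T-T_0)\ge b^4a_z$, and so $v(gT-gT_0)\ge b^3a_z$ for
$g\in\Sigma$. The three estimates together give \eqref{eq:T}.
\end{proof}

For $j\le r_1$ and $z\in B_j$ define
\[
n_{j,v}(z):=\sum_{z'\in B_j\cap\,\cI z}\min(a_z,a_{z'}),
\]
the term $z'=z$ being included. The next lemma says that collisions are inherited along edges, and that
a collision along an outward edge is new.

\begin{lemma}\label{lem:growth}
Let $1\le j\le r_1$, let $y\in B_{j-1}$, and let $z$ be equal or adjacent to $y$. Then
$n_{j,v}(z)\ge n_{j-1,v}(y)$. If moreover $z\notin B_{j-1}$, then
\[
n_{j,v}(z)\ge n_{j-1,v}(y)+c_v(y,z).
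\]
\end{lemma}

\begin{proof}
Fix $t\in F$ with $v(t)=1$. For $\Sigma\subset\cI$, let $\|\Sigma\|$ be the sum of $\min(1,v(gt))$ over
the distinct $\approx$-classes of the elements $gt$, $g\in\Sigma$. Put
$\Sigma_j(z)=\{g\in\cI:gz\in B_j\}$.

The uniformiser $\alpha_z$ is a unit times $t^{a_z}$. By (I1) and (I3), each $z'\in B_j\cap\cI z$
therefore accounts for exactly $a_z$ classes, all of valuation $a_{z'}/a_z$, and different vertices $z'$
give different classes. Hence $n_{j,v}(z)=\|\Sigma_j(z)\|$. As $\cI$ preserves the graph,
$\Sigma_{j-1}(y)\subset\Sigma_j(z)$. This proves the first assertion.

For the second we may assume $c_v(y,z)>0$, so that $\cI y=\cI z$. By Lemmas \ref{lem:log}(b) and
\ref{lem:clean} we have $c_v(y,z)\le a_z$, so it suffices to gain $a_z$.

If $a_z\ge a_y$, compare the two defining sums term by term; the new term $z'=z$ contributes $a_z$. If
$a_z<a_y$, choose $y'\in B_{j-1}\cap\cI y$ with $a_{y'}$ maximal. The elements $g$ with $gz=y'$ lie in
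$\Sigma_j(z)$ and give $a_z$ classes, of valuation $a_{y'}/a_z>1$. None of these classes comes from
$\Sigma_{j-1}(y)$, on which $v(gt)\le a_{y'}/a_y$. So they contribute an additional $a_z$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
The constants of \S\ref{sec:collisions} depend only on $k$. So all the preceding statements hold once
$\delta(S)$ is large in terms of $k$. Dominance was shown in Proposition \ref{prop:forced}(a).

We claim that no vertex lies at distance $r_0$ from $x$. Suppose one does, and let $z\in B_{r_1}$. There
is a sequence $x=z_0,z_1,\dots,z_{r_1}=z$ of consecutively equal or adjacent vertices, such that $z_j$ is
at distance $j$ from $x$ for all $j\le r_0$. Indeed, if $z$ is at distance at least $r_0$, follow a
geodesic to $z$ and stay there. Otherwise go out to distance $r_0$, return to $x$, and then go to $z$;
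this takes at most $3r_0=r_1$ steps.

Since $n_{0,v}(x)=a_x(v)$, Lemma \ref{lem:growth} gives, for each clean $v$,
\[
n_{r_1,v}(z)-a_z(v)\ge a_x(v)-a_z(v)+\sum_{j=1}^{r_0}c_v(z_{j-1},z_j).
\]
Multiply by $w_v$ and sum over the clean $v$. By \eqref{eq:hurwitz}, Proposition \ref{prop:height} and
Lemma \ref{lem:clean}, the terms $a_x-a_z$ contribute at least $-H-1$. By \eqref{eq:edge}, each edge has
total weighted contact at least $2/(kH)$. By Lemmas \ref{lem:log}(b) and \ref{lem:clean}, at most
$1/(kH)$ of this comes from valuations that are not clean. Hence, for every $z\in B_{r_1}$,
\begin{equation}\label{eq:lower}
\sum_{v\ \mathrm{clean}}w_v\big(n_{r_1,v}(z)-a_z(v)\big)\ge\frac{r_0}{kH}-H-1\ge5H .
\end{equation}

On the other hand, split $B_{r_1}$ into clusters. Proposition \ref{prop:collinear} and Lemma
\ref{lem:index}(b) give, for each clean $v$,
\[
\sum_{z\in B_{r_1}}\big(n_{r_1,v}(z)-a_z(v)\big)\le2\,\iota_v(B_{r_1}).
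\]
By Lemma \ref{lem:index}(a), the average over $z$ of the left side of \eqref{eq:lower} is then at most
$4H$. This contradiction proves the claim.

By transitivity, the connected component $X$ of $o$ has at most $b_{r_0}$ vertices. Its stabiliser in
$\Aut(F/\CC)$ is transitive on $X$, and acts through a finite group on the compositum of the fields
$F_y$, $y\in X$. The stabiliser of $o$ has fixed field $\CC(S)$. The whole group has fixed field
\[
\{f\in\CC(S):y(f)=f\text{ for all }y\in X\}=\CC(S)_k .
\]
Hence $[\CC(S):\CC(S)_k]=|X|\le b_{r_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix an integer $k>32/\varepsilon$. Take $N\ge N_k$ so large that Proposition \ref{prop:forced} holds
when $\delta(S)>N$. Suppose that $\delta(S)>N$. Since $c_2-c_1^2\ge\varepsilon c_1^2$, we have
\[
k^2(c_2-c_1^2)>32k\,c_1^2\ge(8k+24)c_1^2 .
\]
So $S$ has a $k$-reflection $Z$, by Proposition \ref{prop:forced}(b). By Theorem \ref{thm:finite}, the
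inclusion $\CC(S)_k\subset\CC(S)$ defines a dominant rational map $S\dashrightarrow S_0$ of degree at
most $N$.

It remains to study its ramification. The divisor cut by $E$ on the strict transform of $Z$ is big, so
its image under $\pr_1$ is a big divisor on $S$. Let $C$ be a component of this image, and choose a
divisor over $C$ in the preimage of $\Delta$ on the normalisation of $Z$. The two projections give
distinct embeddings of $\OO_{S,C}$ in the local ring of that divisor. They agree modulo the maximal
ideal, and they agree on $\OO_{S,C}\cap\CC(S_0)$. This is impossible if $\ord_C$ is unramified over
$\CC(S_0)$. So the map is ramified along every such $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:large}]
The surface $S$ contains no rational curve, so $K_S$ is ample. Choose $\varepsilon>0$ with
$c_1^2\le(1-\varepsilon)c_2$. By Di Cerbo and Di Cerbo \cite{DD}, largeness implies that the global
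Seshadri constant of an ample bundle can be made arbitrarily large on a finite \'etale cover. So there is
a Galois \'etale cover $S'\to S$, with group $G$, such that $\delta(S')>N(\varepsilon)$.

The surface $S'$ has the same slope as $S$. By the preceding proof, $\CC(S')$ has degree at most
$N(\varepsilon)$ over $F'=\CC(S')_k$, and is ramified over it along a big divisor. The set of
$k$-reflections is invariant under automorphisms, so $G$ preserves $F'$. The invariant field $F'^G$ lies
in $\CC(S)$, and $[\CC(S'):F'^G]\le N(\varepsilon)|G|$. Hence $[\CC(S):F'^G]\le N(\varepsilon)$. As
$S'\to S$ is \'etale, this last extension is ramified along the image of that big divisor.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:picard}]
Every curve $C$ is numerically proportional to $K_S$. So $(K_S\cdot C)^2=K_S^2\,C^2\ge K_S^2$, and the
first alternative of Theorem \ref{thm:main} cannot occur.
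\end{proof}

\section{The slope \texorpdfstring{$1$}{1} and curves of small degree}\label{sec:limits}

The threshold in Theorem \ref{thm:main} is sharp. A very general surface of degree $e\ge5$ in $\PP^3$ has
Picard number one and $\delta=e(e-4)$. Its slope is
\[
\frac{(e-4)^2}{e^2-4e+6},
\]
which is less than $1$ and tends to $1$. It has no dominant rational map of degree greater than one onto
a non-rational surface \cite{LP}, and its dominant rational maps to $\PP^2$ have degree at least $e-2$
\cite{BCD}. So Theorem \ref{thm:main} and Corollary \ref{cor:picard} fail for $\varepsilon=0$, and the
bound on the degree must tend to infinity as $\varepsilon\to0$.

We have not proved anything about surfaces whose curves of small degree, such as $(-2)$-curves, persist in
all \'etale covers. In particular, Corollary \ref{cor:large} does not contain Theorem \ref{thm:DL}, which
allows the Albanese map to contract curves, and we make no claim on Reid's conjectures at slope $1/2$.

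Apart from Lemma \ref{lem:sep}, curves of small degree interfere in two places. A rational curve $C$ of
small degree can make $C\times C$ a $k$-reflection, and then Proposition \ref{prop:forced} produces no
correspondence. A correspondence may also contract many curves of small degree, and then Lemma
\ref{lem:exc} gives no useful bound. We know of no example showing that these obstacles are real.

\begin{question}\label{q:all}
Does every minimal surface of general type with $c_1^2\le(1-\varepsilon)c_2$ admit a dominant rational map
onto a surface, of degree at least $2$ and bounded in terms of $\varepsilon$ alone?
\end{question}

The answer is positive for surfaces of bounded volume and for surfaces with a pencil of bounded genus.
Theorem \ref{thm:main} reduces the question to surfaces containing a curve of bounded canonical degree.

\end{document}
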